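\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\tO}{\tilde\Omega}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
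\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Instability of complex hyperbolic lattices]{Arithmetic lattices in
  $\SU(n,1)$ are not \\ stable in permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that no arithmetic lattice in $\SU(n,1)$, $n\geq 2$, is stable in
  permutations. This extends the theorem of Becker and Lubotzky on Kazhdan
  groups to lattices which have the Haagerup property and need not have
  Property~$(\tau)$. The proof rests on an isoperimetric inequality which holds
  uniformly in all coverings of all congruence ball quotients. We also deduce
  cocycle superrigidity for congruence profinite actions, and a lower bound,
  linear in the volume, for the mod~$2$ systole in codimension one.
\end{abstract}

\maketitle

\section{Introduction}

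The symmetric group of a finite set $Y$ carries the normalized Hamming distance
\begin{displaymath}
  d_Y(\sigma,\tau) = |\{y\in Y \mid \sigma(y)\neq\tau(y)\}| \,/\, |Y|.
\end{displaymath}
An \emph{almost action} of a countable group $\Gamma$ is a sequence of maps
$\sigma_k : \Gamma\to\Sym(Y_k)$ such that
$d_{Y_k}(\sigma_k(gh),\sigma_k(g)\sigma_k(h))\to 0$ for all $g$, $h\in\Gamma$.
The group is \emph{stable in permutations} \cite{GR09,AP15} if for every almost
action there are homomorphisms $\tau_k : \Gamma\to\Sym(Y_k)$ such that
$d_{Y_k}(\sigma_k(g),\tau_k(g))\to 0$ for all $g\in\Gamma$.

Free groups, finite groups \cite{GR09} and finitely generated abelian groups
\cite{AP15} are stable, and the finitely generated amenable groups which are
stable have been characterized in \cite{BLT19}. In the opposite direction,
Property~(T) makes finite actions rigid. Two instances of this principle are
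relevant here:
\begin{enumerate}
\item an infinite residually finite group with Property~(T) is not stable in
  permutations \cite{BL20};
\item for a free ergodic profinite action of a group with Property~(T), every
  cocycle with values in a countable group comes from a finite quotient of the
  action \cite{Io11}.
\end{enumerate}
Among lattices in non-compact simple linear Lie groups, (1) leaves aside
exactly those of the groups locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$.
Products of groups offer a substitute for Property~(T), which has been exploited
in \cite{Io20} for (1) and in \cite{DIP23} for (2). Neither mechanism is
available for a lattice in $\SU(n,1)$. Such a lattice has the Haagerup property
\cite{FH74}. Moreover the cocompact lattices defined by hermitian forms have
finite index subgroups which map onto $\ZZ$ \cite{Ka77}, so that they even fail
Property~$(\tau)$. In complex dimension one the known results point towards
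stability: torsion-free non-uniform lattices are free, and closed surface groups
are flexibly stable \cite{LLM19}. To our knowledge the stability problem has
remained open in complex dimension $n\geq 2$.

In this article we solve it for all arithmetic lattices, cocompact or not. More
precisely, for every $n\geq 2$ we prove that:
\begin{enumerate}
\item no arithmetic lattice in $\SU(n,1)$ or $\PU(n,1)$ is stable in
  permutations (Theorem~\ref{thm_unstable});
\item the action of a congruence lattice on its completion along a chain of
  normal congruence subgroups is cocycle superrigid in the sense of \cite{Io11}
  (Theorem~\ref{thm_cocycle}).
\end{enumerate}

Both results come from one isoperimetric statement, Theorem~\ref{thm_sets}.
Consider an arbitrary covering of a congruence ball quotient $M$. It may well
have no spectral gap. Nevertheless, a subset of finite volume whose boundary is
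small \emph{compared with the volume of $M$} is always close to a union of
connected components, with constants that depend only on $n$. In particular, if
$M$ is closed, every hypersurface of $M$ which is non-trivial in mod~$2$
homology has area at least $c_n\vol(M)$ (Corollary~\ref{cor_systole}).

To prove this we apply the heat flow to the indicator function of the subset,
and we transfer the gradient to $M$ by taking its $\ell^2$-norm along the
fibres. The resulting function is concentrated on a small part of $M$, so that
the spectral gap of $M$ applies to it. A K\"ahler Bochner formula then forces the
energy to decay as soon as $\lambda_1(M) > n+1$, and the known bounds towards the
Ramanujan conjectures \cite{BS91,BC05,BB11} are strong enough to give this
inequality. Several ingredients have predecessors. Li and Wang \cite{LW09} play
a Bochner formula against the bottom of the spectrum in order to count the ends
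of K\"ahler manifolds, and Shalom \cite{Sh00} relates the first cohomology of
rank one groups to the decay of matrix coefficients. Smoothing an indicator
function is the method of Ledoux \cite{Le94}, and Kun \cite{Ku16} improves
almost invariant sets of Kazhdan groups by smoothing and taking level sets. Once
Theorem~\ref{thm_sets} is available, the applications follow the lines of
\cite{BL20} and \cite{Io11}.

We do not decide flexible stability or Hilbert--Schmidt stability, and we do not
treat non-arithmetic or real hyperbolic lattices, see
Remarks~\ref{rk_limits} and~\ref{rk_real}.

\section{Notation}
\label{sec_notation}

We fix $n\geq 2$. We denote by $G$ one of the groups $\SU(n,1)$, $\PU(n,1)$, by
$K$ its standard maximal compact subgroup and by $\mathfrak g = \mathfrak
k\oplus\mathfrak p$ the Cartan decomposition. The ball $\BB = G/K$ is given the
metric with sectional curvatures in $[-4,-1]$, and we put $|g| = d(gK,K)$. In
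terms of the matrix units $(e_{ij})_{0\leq i,j\leq n}$, where $0$ is the index of
the negative coordinate, an orthonormal basis of $\mathfrak p$ consists of the
elements $U_j = e_{j0}+e_{0j}$ and $V_j = i(e_{j0}-e_{0j})$, $1\leq j\leq n$. In
$\mathfrak g_\CC$ we put
\begin{displaymath}
  Z_j = (U_j-iV_j)/\sqrt2 = \sqrt2\, e_{j0}, \qquad
  \bar Z_j = (U_j+iV_j)/\sqrt2 = \sqrt2\, e_{0j},
\end{displaymath}
and $J = \sum_k [Z_k,\bar Z_k] = 2\sum_{k\geq 1} (e_{kk}-e_{00})$. We have then
\begin{equation} \label{eq_brackets}
  [\bar Z_j,\bar Z_k] = 0, \qquad [Z_j,\bar Z_k]\in\mathfrak k_\CC, \qquad
  [J,Z_j] = 2(n+1) Z_j.
\end{equation}
We write $a_t = \exp(tU_1)$ and $a = a_1$. Every $g\in G$ belongs to
$Ka_{|g|}K$.

\bigskip

A \emph{$G$-space} is a standard $\sigma$-finite measure space with a measure
preserving Borel action of $G$. Sets and functions are considered modulo null
sets. We denote $\pi(g)f = f(g^{-1}\,\cdot\,)$, and $\pi(\varphi) =
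\int\varphi(g)\pi(g)\,dg$ for $\varphi\in L^1(G)$. A function on a $G$-space is
called \emph{smooth} if it is a smooth vector for the unitary representation
$\pi$ on $L^2$. Scalar products are linear on the right. The Lie algebra
$\mathfrak g_\CC$ acts on smooth functions, and the adjoint of $Z_j$ is $-\bar
Z_j$. We put
\begin{displaymath}
  |\nabla f|^2 = \sum_j |U_jf|^2+|V_jf|^2, \qquad
  \Delta f = -\sum_j (U_j^2+V_j^2)f = -\sum_j(Z_j\bar Z_j+\bar Z_jZ_j)f.
\end{displaymath}
If $f$ is real we have $|\nabla f|^2 = 2\sum_j|Z_jf|^2$, and if $f$ is
$K$-invariant so is $|\nabla f|$.

Let $p_t$ be the heat kernel of $\BB$, viewed as a $K$-biinvariant probability
measure on $G$. On $K$-invariant functions, $\pi(p_t)$ is the semigroup
$e^{-t\Delta}$ generated by the self-adjoint closure of $\Delta$. The first
moment $\int|g|\,dp_t(g)$ is subadditive in $t$ and bounded for $t\leq 1$, hence
it is $O(1+t)$. Recall also that convolution of $K$-biinvariant measures is
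commutative.

For a probability $G$-space $(\Omega,\mu)$ we denote by $\lambda_1(\Omega)$ the
supremum of the numbers $\lambda$ such that
\begin{equation} \label{eq_gap}
  \textstyle \lambda\,\|u-\int u\,d\mu\|_2^2 \leq \|\nabla u\|_2^2
\end{equation}
for all real smooth $K$-invariant functions $u$. The inequality extends to the
$K$-invariant functions $u\in L^2(\Omega)$ which lie in the domain of every
$\xi\in\mathfrak g$, by convolution with smooth approximate units invariant under
conjugation by $K$. If $\Gamma<G$ is a lattice, $\lambda_1(G/\Gamma)$ is the
bottom of the spectrum of the Laplacian of $\Gamma\backslash\BB$ on functions of
mean zero.

A \emph{covering} of $\Omega$ is a $G$-space of the form $\tO = \Omega\times I$,
with $I$ countable, such that the projection to $\Omega$ is equivariant. It is
always equipped with the product $\nu$ of $\mu$ and the counting measure, and its
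\emph{degree} is $|I|$. For instance, if $\Gamma'$ is any subgroup of a lattice
$\Gamma$, the choice of a Borel section makes $G/\Gamma'$ a covering of
$G/\Gamma$. We use the same terminology for actions of $\Gamma$.

\bigskip

Let $\Gamma<G$ be a lattice and $S$ a finite symmetric generating set of
$\Gamma$, with word length $|\cdot|_S$. We normalize the Haar measure so that
$\Gamma$ has covolume $1$. A Borel fundamental domain $\Ff$ for the right action
of $\Gamma$ on $G$ determines an action of $G$ on $\Ff$ and a cocycle $\alpha :
G\times\Ff\to\Gamma$ through the formula $gz = (g\cdot z)\alpha(g,z)$. One can
choose $\Ff$ in such a way that
\begin{equation} \label{eq_integrable}
  \ell(g) := \int_\Ff |\alpha(g,z)|_S\,dz < \infty
  \quad\text{for all } g\in G.
\end{equation}
This is clear for cocompact lattices. For the other ones it is proved in
\cite[Section~3]{Sh00}, where $n\geq 2$ is used. The function $\ell$ is
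measurable, symmetric and subadditive, hence bounded on compact sets by
Steinhaus' theorem.

The $G$-space \emph{induced} from a $\Gamma$-space $W$ is $\hat W = \Ff\times W$,
with the action $g(z,w) = (g\cdot z,\alpha(g,z)w)$. Its $G$-invariant subsets are
the sets $\Ff\times A$, where $A\subset W$ is $\Gamma$-invariant. Induction
transforms coverings into coverings, and the space induced from $\Gamma/\Gamma'$
is $G/\Gamma'$.

\bigskip

Finally, let $F$ be a totally real number field, $E$ a totally imaginary
quadratic extension of $F$, and $B$ a central simple $E$-algebra of degree $n+1$
with an involution $*$ inducing the non-trivial automorphism of $E/F$. Assume
that the $F$-group $\mathbf G = \SU(B,*)$ is isomorphic to $\SU(n,1)$ at one real
place and is compact at the other ones. A \emph{congruence lattice} is the image
in $G$ of a group $\mathbf G(F)\cap K_f$, where $K_f$ is a compact open subgroup
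of the group of finite adelic points. By the classification of the forms of
$\mathrm{SL}_{n+1}$, the \emph{arithmetic lattices} of $G$ are the subgroups
commensurable with a congruence lattice.

\section{Almost invariant sets in coverings}

In this section we show that, in any covering of a congruence quotient, sets of
small perimeter are close to invariant sets. The argument is analytic and applies
to every probability $G$-space with $\lambda_1>n+1$. Arithmetic enters only in
Section~\ref{sec_gap}, where this inequality is checked.

Until then we fix a number $\lambda>n+1$, a probability $G$-space $\Omega$ with
$\lambda_1(\Omega)\geq\lambda$, and a covering $\tO = \Omega\times I$. We put
$\kappa = \sqrt\lambda-\sqrt{n+1} > 0$.

\subsection{A Bochner inequality}

We start with the classical Bochner identities for the two parts of the Hessian
on a K\"ahler--Einstein manifold. In our setting they are computations in the
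enveloping algebra.

\begin{lemma} \label{lem_bochner}
  For every real smooth $K$-invariant function $f$ on $\tO$ we have
  \begin{displaymath}
    \sum_{j,k}\|\bar Z_kZ_jf\|_2^2 = \tfrac14\|\Delta f\|_2^2, \qquad
    \sum_{j,k}\|Z_kZ_jf\|_2^2 = \tfrac14\|\Delta f\|_2^2+(n+1)\|\nabla f\|_2^2.
  \end{displaymath}
\end{lemma}

\begin{proof}
  Since $\mathfrak k_\CC$ annihilates $f$, we have $\bar Z_kZ_jf = Z_j\bar Z_kf$
  by~\eqref{eq_brackets}. In particular $\sum_j\bar Z_jZ_jf = \sum_k Z_k\bar Z_kf
  = -\frac12\Delta f$. As the $\bar Z_j$ commute with each other we get
  \begin{align*}
    \|\bar Z_kZ_jf\|_2^2 &= (\bar Z_kZ_jf \mid Z_j\bar Z_kf)
    = -(\bar Z_j\bar Z_kZ_jf \mid \bar Z_kf) \\
    &= -(\bar Z_k\bar Z_jZ_jf \mid \bar Z_kf)
    = (\bar Z_jZ_jf \mid Z_k\bar Z_kf),
  \end{align*}
  and the first identity follows by summation. For any smooth function $h$ we
  have
  \begin{displaymath}
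    \sum_k \big(\|Z_kh\|_2^2-\|\bar Z_kh\|_2^2\big) = (h\mid Jh).
  \end{displaymath}
  If $h = Z_jf$ then $Jh = [J,Z_j]f = 2(n+1)h$. Since $2\sum_j\|Z_jf\|_2^2 =
  \|\nabla f\|_2^2$, summing over $j$ gives the second identity.
\end{proof}

A spectral gap for $\tO$ would be an inequality of the form $\kappa\|\nabla
f\|_2\leq\|\Delta f\|_2$, which is false in general. The next proposition shows
that it becomes true if one adds an $L^1$ term.

\begin{proposition} \label{prp_nash}
  For every real smooth $K$-invariant function $f$ on $\tO$ we have
  \begin{displaymath}
    \kappa\,\|\nabla f\|_2 \leq \|\Delta f\|_2+\sqrt\lambda\,\|\nabla f\|_1.
  \end{displaymath}
\end{proposition}

\begin{proof}
  We view $v = (\sqrt2\,Z_jf)_j\in L^2(\tO)^n$ as a function on $\Omega$ with
  values in the Hilbert space $\Kk = \ell^2(I)^n$, and we let $G$ and $\mathfrak
  g_\CC$ act on each of the $n$ components separately. Put
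  \begin{displaymath}
    u(\omega) = \|v(\omega)\|_\Kk =
    \Big(\sum_{i\in I}|\nabla f|^2(\omega,i)\Big)^{1/2}.
  \end{displaymath}
  This is a $K$-invariant function on $\Omega$. Since the norm of $\ell^2(I)$ is
  dominated by the one of $\ell^1(I)$, we have
  \begin{equation} \label{eq_norms}
    \|u\|_2 = \|\nabla f\|_2, \qquad \|u\|_1\leq\|\nabla f\|_1.
  \end{equation}

  Let us differentiate $u$ along an element $\xi\in\mathfrak g$. The group $G$
  maps fibres bijectively onto fibres, so that $\pi(g)u = \|\pi(g)v\|_\Kk$. As
  $v$ is smooth, we have in $L^2(\Omega)$
  \begin{displaymath}
    t^{-1}\big(\pi(\exp t\xi)u-u\big) =
    t^{-1}\big(\|v+t\,\xi v\|_\Kk-\|v\|_\Kk\big)+o(1).
  \end{displaymath}
  The quotient on the right is dominated by $\|\xi v\|_\Kk$. Hence it converges
  in $L^2(\Omega)$ as $t\to 0^\pm$, to $\Re(v\mid\xi v)_\Kk/u$ on $\{u>0\}$ and
  to $\pm\|\xi v\|_\Kk$ on $\{u=0\}$. For a one-parameter unitary group, a
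  one-sided derivative is automatically two-sided, so the two limits agree. Thus
  $u$ is in the domain of $\xi$ and $\xi u = \Re(w\mid\xi v)_\Kk$, where $w =
  v/u$ on $\{u>0\}$ and $w=0$ elsewhere. By linearity this gives
  \begin{displaymath}
    Z_ku = \tfrac12(w\mid Z_kv)_\Kk+\tfrac12(\bar Z_kv\mid w)_\Kk.
  \end{displaymath}

  Put $N_+^2 = \sum_k\|Z_kv\|_2^2$ and $N_-^2 = \sum_k\|\bar Z_kv\|_2^2$.
  Lemma~\ref{lem_bochner} reads $N_- = \|\Delta f\|_2/\sqrt2$ and $N_+^2 =
  N_-^2+2(n+1)\|\nabla f\|_2^2$. Since $\|w\|_\Kk\leq 1$ we obtain
  \begin{displaymath}
    \|\nabla u\|_2 = \Big(2\sum_k\|Z_ku\|_2^2\Big)^{1/2}
    \leq\frac{N_++N_-}{\sqrt2}
    \leq\|\Delta f\|_2+\sqrt{n+1}\,\|\nabla f\|_2.
  \end{displaymath}
  On the other hand \eqref{eq_gap} and~\eqref{eq_norms} give
  \begin{displaymath}
    \|\nabla u\|_2\geq\sqrt\lambda\,(\|u\|_2-\|u\|_1)
    \geq\sqrt\lambda\,(\|\nabla f\|_2-\|\nabla f\|_1).
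  \end{displaymath}
  The result follows by comparing these two estimates.
\end{proof}

\subsection{Sets of small perimeter}

It is convenient to measure boundaries at scale one, so that no regularity is
required from the sets.

\begin{definition}
  The \emph{perimeter} of a $K$-invariant subset $D\subset\tO$ of finite measure
  is $\per(D) = \nu(aD\sd D)$.
\end{definition}

\begin{lemma} \label{lem_translate}
  We have $\nu(gD\sd D)\leq(2+|g|)\per(D)$ for all $g\in G$. In particular a set
  of perimeter $0$ is $G$-invariant.
\end{lemma}

\begin{proof}
  The function $g\mapsto\nu(gD\sd D)$ is subadditive and $K$-biinvariant, and it
  equals $\per(D)$ when $|g|=1$. Two points of $\BB$ at distance at most $2$ are
  both at distance exactly $1$ from some third point. Hence any $g\in G$ is a
  product of at most $2+|g|$ elements $h$ with $|h|=1$.
\end{proof}

The next lemma is the main step. It replaces a set of small perimeter by a nearby
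set of much smaller perimeter.

\begin{lemma} \label{lem_improve}
  There is a constant $C_1\geq 1$, depending only on $n$ and $\lambda$, with the
  following property. For every $K$-invariant set $D\subset\tO$ of finite measure
  with $\per(D)\leq 1$, there exists a $K$-invariant set $D'\subset\tO$ such that
  \begin{displaymath}
    \nu(D\sd D')\leq C_1\per(D) \quad\text{and}\quad
    \per(D')\leq C_1\per(D)^{7/6}.
  \end{displaymath}
\end{lemma}

\begin{proof}
  We put $\beta = \per(D)$ and we can assume that $\beta>0$. The letter $C$
  stands for constants depending only on $n$ and $\lambda$. Fix, once for each
  $n$, a $K$-biinvariant probability density $\varphi\in C_c^\infty(G)$ supported
  in $\{|g|\leq 1\}$. For $t\geq 0$ we consider
  \begin{displaymath}
    f_t = \pi(\varphi)\pi(p_t)1_D = e^{-t\Delta}f_0.
  \end{displaymath}
  These functions are smooth and $K$-invariant, with values in $[0,1]$. By
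  Lemma~\ref{lem_translate} we have
  \begin{equation} \label{eq_start}
    \|f_0-1_D\|_2^2\leq\|f_0-1_D\|_1\leq 3\beta.
  \end{equation}

  We first estimate the gradient in $L^1$. For $\xi\in\mathfrak g$ we have
  $\xi\,\pi(\varphi) = \pi(\varphi_\xi)$, where $\varphi_\xi\in C_c^\infty(G)$ is
  a derivative of $\varphi$ and has integral $0$. Therefore
  \begin{displaymath}
    \xi f_t = \iint\varphi_\xi(g)\,(1_{ghD}-1_D)\,dg\,dp_t(h).
  \end{displaymath}
  Using Lemma~\ref{lem_translate} and the bound on the first moment of $p_t$, we
  obtain
  \begin{equation} \label{eq_L1}
    \|\nabla f_t\|_1\leq C(1+t)\beta \quad\text{and}\quad
    \|\nabla f_t\|_\infty\leq C.
  \end{equation}

  Next we consider the energy $\Ee(t) = \|\nabla f_t\|_2^2 = (f_t\mid\Delta
  f_t)$. We have $\Ee(0)\leq C\beta$ by~\eqref{eq_L1}, and $\Ee'(t) = -2\|\Delta
  f_t\|_2^2$. Squaring the inequality of Proposition~\ref{prp_nash} yields
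  \begin{displaymath}
    \kappa^2\Ee(t)\leq-\Ee'(t)+2\lambda\|\nabla f_t\|_1^2
    \leq-\Ee'(t)+C(1+t)^2\beta^2,
  \end{displaymath}
  and by integration
  \begin{displaymath}
    \Ee(t)\leq C\beta e^{-\kappa^2t}+C(1+t)^2\beta^2.
  \end{displaymath}
  We stop the flow at time $T = \beta^{-1/3}\geq 1$. Since $e^{-\kappa^2T}\leq
  1/(\kappa^2T)$ we have
  \begin{equation} \label{eq_energy}
    \Ee(T)\leq C\beta^{4/3} \quad\text{and}\quad
    \int_0^T\Ee(t)\,dt\leq C\beta.
  \end{equation}
  By the spectral theorem and the inequality $(1-x)^2\leq 1-x^2$ on $[0,1]$,
  \begin{displaymath}
    \|f_T-f_0\|_2^2\leq\|f_0\|_2^2-\|f_T\|_2^2 = 2\int_0^T\Ee(t)\,dt.
  \end{displaymath}
  Together with~\eqref{eq_start} and~\eqref{eq_energy} this shows that
  $\|f_T-1_D\|_2^2\leq C\beta$. Hence the set $R_0 = \{|f_T-1_D|\geq 1/3\}$ has
  measure at most $C\beta$.

  Finally we look at the level sets $D_r = \{f_T>r\}$ for $1/3<r<2/3$. They are
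  $K$-invariant and satisfy $D_r\sd D\subset R_0$. It follows that $aD_r\sd D_r$
  is contained in
  \begin{displaymath}
    R = R_0\cup aR_0\cup(aD\sd D),
  \end{displaymath}
  which has measure at most $C\beta$. A point $z$ belongs to $aD_r\sd D_r$ only
  if $r$ lies between $f_T(z)$ and $f_T(a^{-1}z)$. Moreover
  $\|\pi(a)f_T-f_T\|_2\leq\|U_1f_T\|_2\leq\Ee(T)^{1/2}$. Consequently
  \begin{displaymath}
    \int_{1/3}^{2/3}\per(D_r)\,dr\leq\int_R|\pi(a)f_T-f_T|\,d\nu
    \leq\nu(R)^{1/2}\,\Ee(T)^{1/2}\leq C\beta^{1/2}\beta^{2/3},
  \end{displaymath}
  and we can take $D' = D_r$ for a suitable $r$.
\end{proof}

\begin{theorem} \label{thm_sets}
  For every $\lambda>n+1$ there exist $\epsilon_0>0$ and $C_0>0$, depending only
  on $n$ and $\lambda$, such that the following holds. Let $\tO$ be a covering of
  a probability $G$-space $\Omega$ with $\lambda_1(\Omega)\geq\lambda$. Then for
  every $K$-invariant set $D\subset\tO$ of finite measure with
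  $\per(D)\leq\epsilon_0$, there is a $G$-invariant set $D_\infty\subset\tO$ such
  that
  \begin{displaymath}
    \nu(D\sd D_\infty)\leq C_0\per(D).
  \end{displaymath}
\end{theorem}

\begin{proof}
  Take $\epsilon_0 = (2C_1)^{-6}$, so that $C_1\beta^{7/6}\leq\beta/2$ for
  $\beta\leq\epsilon_0$. Starting from $D^0 = D$, Lemma~\ref{lem_improve}
  produces $K$-invariant sets $D^m$ of finite measure such that
  \begin{displaymath}
    \per(D^m)\leq 2^{-m}\per(D) \quad\text{and}\quad
    \nu(D^m\sd D^{m+1})\leq 2^{-m}C_1\per(D).
  \end{displaymath}
  Their indicator functions converge in $L^1(\tO)$ to the indicator function of a
  $K$-invariant set $D_\infty$ with $\nu(D\sd D_\infty)\leq 2C_1\per(D)$. This
  set has perimeter $0$, so it is $G$-invariant by Lemma~\ref{lem_translate}.
\end{proof}

\begin{remark}
  The hypothesis bears on $\per(D)$ itself, the base having measure $1$, and not
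  on the ratio $\per(D)/\nu(D)$. In an infinite cyclic covering of a closed ball
  quotient this ratio can be arbitrarily small, although there is no invariant
  set of finite positive measure. The discreteness of the fibres, which makes the
  absolute size of $\per(D)$ meaningful, was used in~\eqref{eq_norms}.
\end{remark}

\subsection{The spectral gap of congruence quotients}
\label{sec_gap}

We use the following results of Bergeron and Clozel \cite[Introduction,
Th\'eor\`emes~1 and~3]{BC05}, whose normalization of the metric is the same as
ours. If $\Lambda$ is a torsion-free congruence lattice, the non-zero eigenvalues
of the Laplacian on $L^2(\Lambda\backslash\BB)$ are at least $84/25$ when $n=2$,
and at least $2n-1$ when $n+1$ is not a power of $2$. When $n+1$ is a power of $2$
their theorem carries extra hypotheses on $\mathbf G$. We avoid them by the
restriction method of Burger and Sarnak \cite{BS91}, which gives a weaker bound
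that is sufficient for us. It requires a suitable subgroup.

\begin{lemma} \label{lem_subgroup}
  Assume that $n+1 = 2m$ is even. Then there are a totally real extension $L/F$
  and an $L$-form $\mathbf H$ of $\mathrm{SL}_2$ such that
  $\mathrm{Res}_{L/F}\mathbf H$ embeds into $\mathbf G$. Moreover, over $\RR$ this
  subgroup has exactly one non-compact factor, which is conjugate to the standard
  $\SU(1,1)\subset\SU(n,1)$.
\end{lemma}

\begin{proof}
  Let $\Vv$ be a finite set of places of $F$ containing the real places, the
  places where $\mathbf G$ is not quasi-split, and at least one place which
  splits in $E$. By weak approximation and Krasner's lemma there are fields
  $F\subset L\subset L'$, with $[L:F] = m$ and $[L':L] = 2$, such that for
  $v\in\Vv$ the algebra $L'_v = L'\otimes_FF_v$ is an unramified field extension
  of $F_v$ if $v$ splits in $E$, and is $F_v^{2m}$ otherwise. In particular $L'$
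  is totally real and $L'E$ is a field of degree $2m$ over $E$.

  We claim that $L'E$ embeds into $B$ in such a way that $*$ induces complex
  conjugation. For a field of maximal degree and an involution of the second kind,
  such an embedding exists as soon as it exists over every completion $F_v$
  \cite[Theorem~A(i)]{PR10}.

  If $v$ splits in $E$, then $B\otimes_FF_v = B'\times B'^{\mathrm{op}}$ with the
  exchange involution, and we have to embed $L'_v$ into $B'$. This is possible
  because $L'_v$ is a field of degree $2m$ when $v\in\Vv$, and $B'$ is a matrix
  algebra when $v\notin\Vv$.

  If $v$ does not split, then $B\otimes_FF_v = M_{2m}(E_v)$ and $*$ is the adjoint
  with respect to a hermitian form. When $v\in\Vv$ it suffices to diagonalize this
  form. When $v\notin\Vv$ the form is hyperbolic, and we need an invertible $b\in
  L'_v$ such that the form $\Tr(b\bar xy)$ on $L'_v\otimes_{F_v} E_v$ is
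  hyperbolic. If $E_v$ embeds into every field factor of $L'_v$, then
  $L'_v\otimes_{F_v} E_v$ is a product of two ideals exchanged by conjugation,
  which are totally isotropic, so any $b$ works. Otherwise, by local class field
  theory, some norm from $L'_v$ is not a norm from $E_v$. The determinant of the
  form then takes both values modulo norms as $b$ varies, so both isometry classes
  of hermitian forms of rank $2m$ occur. This proves the claim.

  The centralizer of $L$ in $B$ is now a $*$-stable quaternion algebra over $LE$,
  and we take for $\mathbf H$ its special unitary group. At the non-compact place,
  the minimal idempotents of $L\otimes_F\RR = \RR^m$ decompose $\CC^{n,1}$ into
  $m$ orthogonal planes, exactly one of which has signature $(1,1)$. This gives
  the last assertion.
\end{proof}

\begin{proposition} \label{prp_gap}
  Put $\lambda(2) = \frac{84}{25}$, and $\lambda(n) =
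  \frac{25}{32}\left(2n-\frac{25}{32}\right)$ for $n\geq 3$. Then
  $\lambda_1(G/\Lambda)\geq\lambda(n)>n+1$ for every congruence lattice
  $\Lambda<G$.
\end{proposition}

\begin{proof}
  We have $\lambda(2)>3$ and $\lambda(3) = 4175/1024>4$, and $\lambda(n)-n$ is
  increasing for $n\geq 3$. Passing to a smaller congruence lattice can only
  decrease $\lambda_1$, so we can assume that $G = \SU(n,1)$ and that $\Lambda$
  is torsion-free. The essential spectrum of $\Lambda\backslash\BB$ is contained
  in $[n^2,\infty)$, hence it suffices to consider eigenvalues below $n^2$. If $n$
  is even, $n+1$ is not a power of $2$ and the results of \cite{BC05} quoted above
  apply.

  Assume that $n$ is odd and let $s(2n-s)$ be an eigenvalue, with $0<s<n$. The
  corresponding spherical function $\phi$ of $G$ satisfies $\phi(a_t)\asymp
  e^{-st}$ as $t\to\infty$. Conjugating if necessary, we can assume that the
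  subgroup of Lemma~\ref{lem_subgroup} has the standard $\SU(1,1)$ as its
  non-compact factor, so that it contains the elements $a_t$. By
  \cite[Theorem~1.1]{BS91}, the restriction of an automorphic representation to a
  semisimple rational subgroup is weakly contained in the automorphic dual of that
  subgroup. Thus the restriction of $\phi$ to $\SU(1,1)$ is an average of
  spherical functions from the automorphic dual of $\mathbf H$. The constant
  function has weight $0$ in this average, because $\phi$ vanishes at infinity.

  Cuspidal representations of $\mathrm{GL}_2$ over any number field satisfy the
  bound $\theta = 7/64$ towards the Ramanujan conjecture at every place
  \cite{BB11}, and this passes to $\mathbf H$ by the Jacquet--Langlands
  correspondence. Hence the non-constant spherical functions above are uniformly
  $O(e^{-(1-2\theta)t})$ at $a_t$. We conclude that $s\geq 1-2\theta = 25/32$.
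\end{proof}

\section{Rigidity of congruence actions}

From now on $\epsilon_0$ and $C_0$ are the constants of Theorem~\ref{thm_sets}
for $\lambda = \lambda(n)$. They depend only on $n$.

\subsection{Stability in permutations}

We first transfer Theorem~\ref{thm_sets} to the lattice. For a subset $A$ of a
$\Gamma$-space $(W,\nu)$ we put $\partial A = \max_{s\in S}\nu(sA\sd A)$. The
integer $d$ below will take care of arithmetic lattices which are not congruence
lattices.

\begin{proposition} \label{prp_discrete}
  Let $\Gamma<G$ be a lattice and $d\geq 1$. There exist $\epsilon>0$ and $C>0$,
  depending only on $\Gamma$, $S$ and $d$, with the following property. Let $X$
  be a probability $\Gamma$-space such that $\hat X$ is, up to the normalization
  of the measure, a covering of degree at most $d$ of a probability $G$-space
  $\Omega$ with $\lambda_1(\Omega)\geq\lambda(n)$. Let $W$ be a covering of $X$,
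  and $A\subset W$ a set of finite measure with $\partial A\leq\epsilon$. Then
  there is a $\Gamma$-invariant set $A'\subset W$ such that $\nu(A\sd A')\leq
  C\,\partial A$.
\end{proposition}

\begin{proof}
  Let $\hat\nu$ be the measure of $\hat W$, and let $h$ be the indicator function
  of $\Ff\times A$. Denote by $\ell_1$ the supremum on $\{|g|\leq 1\}$ of the
  function $\ell$ from~\eqref{eq_integrable}. For $|g|\leq 1$ we have
  \begin{displaymath}
    \|\pi(g)h-h\|_1 = \int_\Ff\nu(\alpha(g,z)A\sd A)\,dz\leq\ell_1\,\partial A.
  \end{displaymath}
  In particular the average $\bar h$ of $h$ over $K$ satisfies $\|\bar
  h-h\|_1\leq\ell_1\partial A$. The set $D = \{\bar h>1/2\}$ is $K$-invariant and
  $|1_D-h|\leq 2|\bar h-h|$, so that
  \begin{displaymath}
    \|1_D-h\|_1\leq 2\ell_1\,\partial A \quad\text{and}\quad
    \hat\nu(aD\sd D)\leq 5\ell_1\,\partial A.
  \end{displaymath}

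  If $d'\leq d$ is the degree of $\hat X$ over $\Omega$, then $(\hat W,d'\hat\nu)$
  is a covering of $\Omega$. Hence Theorem~\ref{thm_sets} applies as soon as
  $5d\ell_1\partial A\leq\epsilon_0$. It gives a $G$-invariant set $D_\infty$ with
  $\hat\nu(D\sd D_\infty)\leq 5C_0\ell_1\partial A$. We have $D_\infty = \Ff\times
  A'$ for a $\Gamma$-invariant set $A'$, and $\nu(A\sd
  A')\leq(2+5C_0)\ell_1\partial A$.
\end{proof}

As in \cite{BL20}, our almost actions are obtained by removing one point from a
transitive action. Proposition~\ref{prp_discrete} takes the place of
Property~(T). It is essential that it holds for all coverings, since nothing is
known about the actions $\tau_k$ below.

\begin{theorem} \label{thm_unstable}
  Let $n\geq 2$ and let $\Gamma$ be an arithmetic lattice in $\SU(n,1)$ or
  $\PU(n,1)$. Then $\Gamma$ is not stable in permutations.
\end{theorem}

\begin{proof}
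  Let $\Lambda$ be a congruence lattice commensurable with $\Gamma$ and put $d =
  [\Lambda:\Gamma\cap\Lambda]$. Choose congruence lattices $\Lambda_k<\Lambda$
  whose indices tend to infinity. We put $\Gamma_k = \Gamma\cap\Lambda_k$ and
  $X_k = \Gamma/\Gamma_k$, so that $|X_k|\to\infty$. The induced space
  $G/\Gamma_k$ covers $G/\Lambda_k$ with degree $[\Lambda_k:\Gamma_k]\leq d$. By
  Proposition~\ref{prp_gap}, Proposition~\ref{prp_discrete} applies to all the
  spaces $X_k$ with the same constants.

  Pick $x_k\in X_k$ and put $Y_k = X_k\setminus\{x_k\}$. For $g\in\Gamma$ we
  define a permutation $\sigma_k(g)$ of $Y_k$ by $\sigma_k(g)y = gy$ if $gy\neq
  x_k$, and $\sigma_k(g)y = gx_k$ otherwise. We have $\sigma_k(gh)y =
  \sigma_k(g)\sigma_k(h)y$ unless $hy = x_k$ or $ghy = x_k$. Hence $(\sigma_k)_k$
  is an almost action.

  Suppose that there are homomorphisms $\tau_k : \Gamma\to\Sym(Y_k)$ such that
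  $d_{Y_k}(\sigma_k(s),\tau_k(s))\to 0$ for all $s\in S$. The set $W_k =
  X_k\times Y_k$, with the action $g(x,y) = (gx,\tau_k(g)y)$, is a covering of
  $X_k$ in which every point has measure $1/|X_k|$. The diagonal $A_k =
  \{(y,y)\mid y\in Y_k\}$ satisfies
  \begin{displaymath}
    \partial A_k\leq 2\max_{s\in S}d_{Y_k}(\sigma_k(s),\tau_k(s))+2/|X_k|\to 0.
  \end{displaymath}
  Thus for large $k$ there is a $\Gamma$-invariant set $A'_k\subset W_k$ with
  $|A_k\sd A'_k| = o(|X_k|)$.

  Since $\Gamma$ is transitive on $X_k$, all fibres of $A'_k$ over $X_k$ have the
  same cardinality $|A'_k|/|X_k|$. This integer tends to $1$. So for large $k$ the
  set $A'_k$ is the graph of an equivariant map $\psi_k : X_k\to Y_k$, and
  $\psi_k(y) = y$ for all but $o(|X_k|)$ points $y\in Y_k$. By transitivity again,
  the non-empty fibres of $\psi_k$ all have the same cardinality, which is at
  least $2$ because $|Y_k|<|X_k|$. Hence the image of $\psi_k$ has at most
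  $|X_k|/2$ elements, a contradiction.
\end{proof}

\begin{remark} \label{rk_limits}
  The almost actions $\sigma_k$ can be corrected by adding one point, so they say
  nothing about flexible stability. They do not decide Hilbert--Schmidt stability
  either, because a unitary representation does not define a covering.
  Arithmeticity was used only through Proposition~\ref{prp_gap}: the proof applies
  to any lattice with subgroups $\Gamma_k$ of unbounded finite index such that
  $\inf_k\lambda_1(G/\Gamma_k)>n+1$. We do not know whether the non-arithmetic
  lattices, of which examples are known for $n=2$ and $n=3$, have such subgroups.
\end{remark}

\subsection{Cocycle superrigidity}

We recall a criterion of Ioana \cite[Corollary~2.2]{Io11}, which holds for any
countable group $\Gamma$. Let $(X,\mu)$ be an ergodic probability $\Gamma$-space
and $c : \Gamma\times X\to Q$ a measurable cocycle with values in a countable
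group. If there is $\delta<1/8$ such that
\begin{equation} \label{eq_ioana}
  (\mu\times\mu)\{(x,y)\mid c(g,x)\neq c(g,y)\}\leq\delta
  \quad\text{for all } g\in\Gamma,
\end{equation}
then $c$ is cohomologous to a homomorphism $\Gamma\to Q$.

\begin{theorem} \label{thm_cocycle}
  Let $\Gamma<G$ be a congruence lattice and $(\Gamma_k)_k$ a decreasing sequence
  of normal congruence subgroups of $\Gamma$. Let $\Gamma$ act by left
  translations on the compact group $X = \varprojlim\Gamma/\Gamma_k$. Then every
  measurable cocycle $c : \Gamma\times X\to Q$ with values in a countable group is
  cohomologous to a cocycle which factors through $\Gamma\times\Gamma/\Gamma_k$
  for some $k$.
\end{theorem}

\begin{proof}
  The union of the increasing subrepresentations $L^2(G/\Gamma_k)$ is dense in
  $L^2(\hat X)$. Hence $\lambda_1(\hat X)\geq\lambda(n)$, and
  Proposition~\ref{prp_discrete} applies to $X$ with $d=1$.

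  We can assume that the cocycle identity holds everywhere. For $t\in X$, let
  $W_t$ be the covering $X\times Q$ of $X$ with the action
  \begin{displaymath}
    g(x,q) = \big(gx,\ c(g,xt)\,q\,c(g,x)^{-1}\big).
  \end{displaymath}
  In $W_t$ the set $A = X\times\{e\}$ satisfies $\nu(gA\sd A) = 2\mu\{x\mid
  c(g,xt)\neq c(g,x)\}$. Translations are continuous in measure, so $\partial
  A\to 0$ as $t\to e$. Denote by $X^k$ the kernel of $X\to\Gamma/\Gamma_k$. By
  Proposition~\ref{prp_discrete} we can fix $k$ such that, for all $t\in X^k$,
  there is a $\Gamma$-invariant set $A_t\subset W_t$ with $\nu(A\sd A_t)\leq
  1/10$.

  Let $X_b$, $b\in\Gamma/\Gamma_k$, be the cosets of $X^k$, with their normalized
  measures $\mu_b$. The group $\Gamma_k$ preserves each of them and acts
  ergodically on it. Put
  \begin{displaymath}
    \delta_b(t) = \sup_{g\in\Gamma_k}\mu_b\{x\in X_b\mid c(g,xt)\neq c(g,x)\}.
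  \end{displaymath}
  Since $A_t\cap(X_b\times Q)$ is $\Gamma_k$-invariant, the triangle inequality
  gives
  \begin{displaymath}
    \mu(X_b)\,\delta_b(t)\leq\nu\big((A\sd A_t)\cap(X_b\times Q)\big).
  \end{displaymath}
  Thus $\sum_b\mu(X_b)\delta_b(t)\leq 1/10$ for all $t\in X^k$, and there is an
  index $b$ for which the mean of $\delta_b$ over $X^k$ is at most $1/10$. If
  $x\in X_b$ and $t\in X^k$ are independent and uniformly distributed, then
  $(x,xt)$ has law $\mu_b\times\mu_b$. Hence the restriction of $c$ to
  $\Gamma_k\times X_b$ satisfies~\eqref{eq_ioana} with $\delta = 1/10$. Replacing
  $c$ by a cohomologous cocycle, we can assume that this restriction is a
  homomorphism $\rho : \Gamma_k\to Q$.

  For $y\in\Gamma/\Gamma_k$ choose $g_y\in\Gamma$ such that $g_yb = y$, and put
  $\eta(x) = c(g_y^{-1},x)$ for $x\in X_y$. For $g\in\Gamma$ and $x\in X_y$ the
  cocycle identity gives
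  \begin{displaymath}
    \eta(gx)\,c(g,x)\,\eta(x)^{-1} = c(g_{gy}^{-1}gg_y,\ g_y^{-1}x)
    = \rho(g_{gy}^{-1}gg_y),
  \end{displaymath}
  which depends only on $g$ and $y$.
\end{proof}

\subsection{Isoperimetry and systoles}

We end with the Riemannian form of Theorem~\ref{thm_sets}. For the growth of
systoles of all dimensions in congruence towers we refer to \cite{BW24}.

\begin{corollary} \label{cor_systole}
  For every $n\geq 2$ there is a constant $c_n>0$ such that the following holds
  for every torsion-free congruence lattice $\Lambda<G$, with $M =
  \Lambda\backslash\BB$.
  \begin{enumerate}
  \item Let $N$ be a connected Riemannian covering of $M$, of finite or infinite
    degree. Every compact domain $D\subset N$ with smooth boundary and
    $\vol(D)\leq\frac12\vol(N)$ satisfies
    \begin{displaymath}
      \area(\partial D)\geq 2c_n\min(\vol(D),\vol(M)).
    \end{displaymath}
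  \item If $M$ is closed, every smooth closed hypersurface $\Sigma\subset M$ which
    is non-zero in $H_{2n-1}(M;\ZZ/2\ZZ)$ satisfies $\area(\Sigma)\geq
    c_n\vol(M)$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Write $N = K\backslash G/\Lambda'$ with $\Lambda'<\Lambda$, and lift $D$ to a
  $K$-invariant subset $\tilde D$ of the covering $G/\Lambda'$ of $G/\Lambda$. The
  measure $\nu$ corresponds to $\vol/\vol(M)$. For $f\in C_c^\infty(N)$ we have
  $\|\pi(a)f-f\|_1\leq\|U_1f\|_1\leq\|\nabla f\|_1$. Approximating $1_D$ by such
  functions we get $\per(\tilde D)\leq\area(\partial D)/\vol(M)$. If
  $\area(\partial D)\leq\epsilon_0\vol(M)$, Theorem~\ref{thm_sets} applies. The
  invariant subsets of $G/\Lambda'$ are null or conull, so it yields $\vol(D)\leq
  C_0\area(\partial D)$. This proves (1) with $2c_n = \min(\epsilon_0,C_0^{-1})$.

  In (2), the hypersurface $\Sigma$ is the transverse zero set of a section
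  $\zeta$ of a real line bundle, which is non-trivial by Poincar\'e duality. The
  unit sphere bundle $N$ is then a connected double covering of $M$. The domain
  $D = \{v\in N\mid(v\mid\zeta)\geq 0\}$ has volume $\vol(M)$ and its boundary has
  area $2\area(\Sigma)$, so (2) follows from (1).
\end{proof}

\begin{remark} \label{rk_real}
  The real hyperbolic analogue of Corollary~\ref{cor_systole} is false. Some
  closed congruence real hyperbolic manifolds contain non-separating totally
  geodesic hypersurfaces \cite{Mi76}. In deep congruence coverings, a component of
  the preimage of such a hypersurface is still non-separating, and its area is
  negligible compared with the volume. The stability problem for lattices in
  $\SO(n,1)$ therefore calls for a different argument.
\end{remark}

\end{document}
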